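\documentclass{amsart}

\usepackage{amsmath, amssymb, mathrsfs}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sF}{\mathscr{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[Non-vanishing in characteristic two]{On Chowla's non-vanishing conjecture \\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the density form of Chowla's non-vanishing conjecture over every global function field of characteristic $2$: when quadratic characters $\chi$ are ordered by conductor, $L(1/2,\chi) \neq 0$ for $100\%$ of them. Earlier results of this kind require odd characteristic. A central zero is detected by a matrix over a $2$-adic group ring, built from flat cohomology. We compute the quadratic term of this matrix modulo the maximal ideal and find a residue pairing of large rank. A general equidistribution result for group rings then shows that this single term forces the matrix to have trivial kernel at almost every character. The same argument proves that $100\%$ of the quadratic twists of a supersingular elliptic curve defined over $\F_2$ have rank zero.
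\end{abstract}

\maketitle

\section*{Introduction}

We study the central values of quadratic $L$-functions over a global function field of characteristic $2$, and show that almost all of them are non-zero.

Chowla conjectured that $L(1/2,\chi) \neq 0$ for every quadratic Dirichlet character \cite{chowla}; over $\Q$, Soundararajan established this for a positive proportion \cite{sound}. Over a function field there can be infinitely many exceptions, as was shown by W.~Li \cite{li}, and the conjecture becomes the assertion that the exceptions have density zero. For $\F_q(t)$ with $q$ odd, Bui and Florea obtained non-vanishing for more than $94\%$ of the characters \cite{bf}, and Ellenberg, Li and Shusterman gave a bound for the proportion of exceptions which tends to zero as $q$ grows \cite{els}. Density zero for a fixed field was recently reached by Koymans, Pagano and Shusterman, over $\F_q(t)$ with $q \equiv 1 \bmod 8$ \cite{kps}. The preprint \cite{odd} treats global function fields of odd characteristic.

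None of these results includes characteristic $2$, where quadratic characters come from Artin-Schreier theory and all ramification is wild. In this case some non-vanishing is automatic, because $\sqrt{q}$ cannot be a Frobenius eigenvalue of an ordinary curve. However, a double cover fails to be ordinary as soon as its conductor has an exponent larger than $2$, and this happens with positive probability (see \cite{sankar}). If the base curve is not ordinary, then none of its covers is. The following theorem settles the conjecture in characteristic $2$, with no restriction on the constant field or on the base curve (see Theorem~6.2).

\medskip

\noindent{\bf Theorem.} \emph{Let $k$ be a global function field of characteristic $2$. Let $\sF(n)$ be the set of quadratic characters of $k$ whose conductor has degree $2n$. Then:}
\begin{itemize}
   \item[(i)] (Non-vanishing) \emph{The proportion of $\chi \in \sF(n)$ with $L(1/2,\chi) \neq 0$ tends to $1$ as $n \rightarrow \infty$.}
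   \item[(ii)] (Ranks) \emph{If $\mathcal{E}$ is a supersingular elliptic curve over $\F_2$, the proportion of $\chi \in \sF(n)$ for which the twist $\mathcal{E}^\chi$ has rank zero over $k$ tends to $1$ as $n \rightarrow \infty$.}
\end{itemize}

\medskip

\noindent{\bf Remark.} \emph{No average over the conductor is needed: Theorem~6.1 applies to the characters of one conductor $2D$, provided that $D$ is within bounded distance of a reduced divisor. The proof covers the central point and the other points $s$ described in \S~3.1. We make no claim for the remaining points of the critical line, and we do not give a rate of convergence.}

\medskip

The argument is $2$-adic. We fix $\chi$ and multiply it by the Artin-Schreier characters $\chi_f$, where $f$ runs through a vector space $V$ of functions having a simple pole at one place $P$ of large degree. There is a matrix $A$ of bounded size, over a $2$-adic group ring, whose specialization $A(f)$ has a kernel whenever $L(1/2,\chi\chi_f) = 0$. After division by $4$ and reduction, the second differences of $A(f)$ turn out to be the bilinear forms
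\begin{equation*}
   (f_1,f_2) \mapsto \Tr \left( \Res_P(f_1 \omega) \Res_P(f_2 \omega') \right),
\end{equation*}
where $\omega$ and $\omega'$ are non-zero differentials with few poles. Such a differential cannot vanish at $P$, so these forms have large rank.

By itself this controls only one $2$-adic digit of $A(f)$, whereas density zero requires arbitrarily many. The $j$-th digit is governed by a $j$-linear form, which we never compute. Instead, we observe that the bilinear form is recovered from the $j$-linear one by repeating an argument. The comparison between analytic rank and partition rank, due to Janzer \cite{janzer} and Mili\'cevi\'c \cite{milicevic}, then shows that all of the higher forms have small bias.

Several ideas are borrowed. The study of $2$-adic invariants through their differences along cubes of quadratic twists goes back to Smith \cite{smith}. That high rank passes from a polynomial to its $2$-adic roots is a theme of Tao and Ziegler \cite{tz}. Matrices over group rings which govern all the twists of a Selmer group appear in the work of Mazur and Rubin \cite{mr}, based on the Selmer complexes of Nekov\'a\v{r} \cite{nekovar}. The use of differentials for descent in characteristic $p$ is classical; see \cite{ulmer}.

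The article is arranged as follows. In \S~1 we recall the conductors of Artin-Schreier characters, prove that exact differentials form a free Galois module in a weakly ramified extension, and count characters. In \S~2 we prove the equidistribution result for matrices over group rings; this section involves no arithmetic. In \S~3 a zero of $L(s,\chi)$ is turned into a flat cohomology class. The matrix $A$ is constructed in \S~4, and its quadratic term is computed in \S~5. The main theorems are deduced in \S~6.

\section{Artin-Schreier characters}

Let $k$ be the function field of a smooth projective geometrically connected curve $X$ of genus $g$ over $\F_q$, $q = 2^r$. For a place $v$, let $k_v$, $\cO_v$, $\fp_v$ and $\kappa_v$ be the completion, its ring of integers, its maximal ideal and its residue field. Write $q_v$ for the cardinality of $\kappa_v$.

Given a non-empty finite set $S$ of places and a finite separable extension $L/k$, let $R_L$ be the ring of elements of $L$ that are regular away from $S$. Let $L_S$ be the product of the completions of $L$ at the places above $S$, and let $\cO_{L,S}$ be the product of their rings of integers.

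\subsection{Conductors}
A quadratic character is a continuous homomorphism from the absolute Galois group of $k$ to $\{ \pm 1 \}$. Each one is the character $\chi_f$ of an equation $y^2 + y = f$, where $f \in k$ is unique modulo elements $x^2 + x$. Modulo such elements of $k_v$ and modulo $\cO_v$, the function $f$ has a unique representative $\sum_{i \text{ odd}} c_i t^{-i}$, where $t$ is a uniformizer and $c_i \in \kappa_v$. If the representative is zero, $\chi_f$ is unramified at $v$. If it has a pole of order $2m-1$, the conductor exponent is $2m$. Thus the conductor of a quadratic character $\chi$ is $2D_\chi$, for an effective divisor $D_\chi$. Set
\begin{equation*}
   \sF(D) = \left\{ \chi \mid D_\chi = D \right\}, \qquad \sF(n) = \bigcup_{\deg D = n} \sF(D).
\end{equation*}
The \emph{excess} of an effective divisor $D = \sum D_v v$ is $\ex(D) = \deg(D - D_{\rm red})$.

Let $L_w/k_v$ be a separable extension with ramification index $e$ and different exponent $\delta$. For a differential $\omega$ of $k_v$ and an integer $i$, we have (Chapter~III of \cite{serre})
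\begin{equation} \label{different}
   \ord_w(\omega) = e \ord_v(\omega) + \delta, \qquad \Tr(\fp_w^i) = \fp_v^{\lfloor (i+\delta)/e \rfloor}.
\end{equation}
For the quadratic extension attached to $\chi$, the exponent $\delta$ is the conductor exponent of $\chi$. Call an elementary abelian $2$-extension of $k$ \emph{weakly ramified} at $v$ if all of its characters have conductor exponent at most $2$ at $v$. In this case the conductor-discriminant formula gives $\delta = 2(e-1)$.

\subsection{Exact differentials}
For a reduced $\F_2$-algebra $R$, define the additive group
\begin{equation*}
   B(R) = R / \left\{ x^2 \mid x \in R \right\}.
\end{equation*}
If $R$ is one of the rings $R_L$, $L_S$ or $\cO_{L,S}$, we identify $B(R)$ with a group of differentials by means of $x \mapsto dx$. In particular, the inclusions among these rings induce injective maps on $B$.

Notice that $B(R_L)$ consists of all exact differentials of $L$ that are regular away from $S$. Indeed, if $dx$ is regular at a place, then the polar part of $x$ at that place is a square. By the Chinese remainder theorem, these polar parts can all be removed by subtracting a square from $x$.

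The next lemma is a variant of the known freeness of ideals in weakly ramified extensions \cite{kock}.

\subsection{Lemma} \emph{Let $L/k$ be a finite elementary abelian $2$-extension with group $\Gamma$, weakly ramified outside $S$. Then $B(R_L)$ and $B(L_S)$ are free $\F_2[\Gamma]$-modules. If $L'$ is the fixed field of a subgroup $\Gamma'$, their $\Gamma'$-invariants are $B(R_{L'})$ and $B(L'_S)$.}

\medskip

\noindent\emph{Proof.} Let $\mathfrak{a}$ be the product of the primes of $R_L$ that are ramified over $k$. Its invariants form the product of the ramified primes of $R_k$. By \eqref{different} with $i = 1$ and $\delta = 2(e-1)$, this is also the trace of $\mathfrak{a}$. Hence $\hat{H}^0(\Gamma,\mathfrak{a}) = 0$, and $\mathfrak{a}$ is free over $\F_2[\Gamma]$ (Chapter~IX, Theorem~5 of \cite{serre}).

Squaring is bijective on $R_L/\mathfrak{a}$, which is a product of finite fields. It follows that there is an exact sequence
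\begin{equation*}
   0 \longrightarrow \mathfrak{a} \xrightarrow{\ x \mapsto x^2 \ } \mathfrak{a} \longrightarrow B(R_L) \longrightarrow 0.
\end{equation*}
Free $\F_2[\Gamma]$-modules are injective, so the sequence splits. Thus $B(R_L)$ is projective over a local ring, hence free. Furthermore, the sequence remains exact on $\Gamma'$-invariants. Since $\mathfrak{a} \cap R_{L'}$ is a product of distinct primes, the resulting cokernel is $B(R_{L'})$. The same argument applies with $L_S$ in place of $\mathfrak{a}$, by the normal basis theorem. \qed

\subsection{Lemma} \emph{There is a constant $C$, depending only on $k$, such that for all large $n$ and all $b \geq 0$}
\begin{equation*}
   \# \left\{ \chi \in \sF(n) \mid \ex(D_\chi) > b \right\} \leq C q^{-b/2} \, \# \sF(n).
\end{equation*}

\noindent\emph{Proof.} There are finitely many everywhere unramified quadratic characters. Therefore the local description in \S~1.1 gives $\# \sF(D) = O(q^{\deg D})$. If $\ex(D) > b$, then $D \geq 2D'$ for an effective divisor $D'$ of degree greater than $b/2$. The number of effective divisors of degree $i$ is $O(q^i)$, so the number of such $D$ of degree $n$ is $O(\sum_{i > b/2} q^i q^{n-2i})$. The left hand side is therefore $O(q^{2n-b/2})$.

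It remains to show that $\# \sF(n) \gg q^{2n}$. A function $f$ with reduced polar divisor $D$ has $\chi_f \in \sF(D)$. At most $q$ such functions give the same character, since $x^2 + x$ has a multiple pole unless $x$ is constant. By Riemann-Roch and inclusion-exclusion, the number of functions with polar divisor $D$ is
\begin{equation*}
   q^{1-g} \prod_{v \mid D} (q_v - 1) + O \left( \# \left\{ D' \mid 0 \leq D' \leq D \right\} \right).
\end{equation*}
Summed over reduced $D$ of degree $n$, the error terms contribute $O(nq^n)$. For the main terms, let $Z_X$ be the zeta function of $X$ and write
\begin{equation*}
   \prod_v \left( 1 + (q_v-1) u^{\deg v} \right) = Z_X(qu) \prod_v \left( 1 - u^{\deg v} - q_v(q_v-1) u^{2 \deg v} \right).
\end{equation*}
The last product converges absolutely for $|u| < q^{-3/2}$ and is positive at $u = q^{-2}$. In this disc, $Z_X(qu)$ has just one pole, which is simple and lies at $u = q^{-2}$. Hence the coefficient of $u^n$ is asymptotic to a positive multiple of $q^{2n}$. \qed

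\section{On matrices over $2$-adic group rings}

\subsection{Notation}
Let $\fo$ be the ring of integers of a totally ramified finite extension of $\Q_2$, with uniformizer $\varpi$. A bar denotes reduction modulo $\varpi$. Let $V$ be a finite dimensional $\F_2$-vector space and let $G = \Hom(V,\F_2)$, with pairing $\langle f,\gamma \rangle$. Averages and the uniform probability measure on $V$ are written $\mathbb{E}$ and $\mu$.

An element $a = \sum a_\gamma [\gamma]$ of $\fo[G]$ defines a function on $V$ and, for each $j \geq 1$, a $j$-linear form with values in $\F_2$:
\begin{equation*}
   a(f) = \sum_\gamma a_\gamma (-1)^{\langle f,\gamma \rangle}, \qquad
   a^{(j)}(f_1,\ldots,f_j) = \sum_\gamma \bar{a}_\gamma \langle f_1,\gamma \rangle \cdots \langle f_j,\gamma \rangle.
\end{equation*}
The same notation is used for matrices, entry by entry. Since $x^2 = x$ in $\F_2$, we have
\begin{equation} \label{repeat}
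   a^{(j)}(f_1,f,\ldots,f) = a^{(2)}(f_1,f), \quad j \geq 2.
\end{equation}
Let $\Delta_{f_1} a(f) = a(f+f_1) - a(f)$. This operator multiplies the term of index $\gamma$ by $-2$ if $\langle f_1,\gamma \rangle = 1$, and by $0$ otherwise. Thus, for $a \in \Z_2[G]$,
\begin{equation} \label{differences}
   \Delta_{f_1} \cdots \Delta_{f_j} a(f) \equiv 2^j a^{(j)}(f_1,\ldots,f_j) \mod 2^{j+1}.
\end{equation}

We need the following theorem of Janzer \cite{janzer} and Mili\'cevi\'c \cite{milicevic}, in qualitative form. \emph{Given $j \geq 2$ and $\theta > 0$, there is an integer $t$, independent of $V$, with the following property. If $\Phi : V^j \rightarrow \F_2$ is multilinear and $\mathbb{E} (-1)^\Phi \geq \theta$, then $\Phi = \sum_{i=1}^t \Phi_i \Phi_i'$, where for each $i$ the forms $\Phi_i$ and $\Phi_i'$ are multilinear in two complementary non-empty sets of the variables.}

Let $\psi(x) = e^{2 \pi i x}$ be the standard character of $\Q_2/\Z_2$.

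\subsection{Lemma} \emph{Given $j \geq 2$ and $\theta > 0$, there is an integer $\rho$, independent of $V$, such that}
\begin{equation*}
   \left| \mathbb{E}_f \, \psi \left( a(f)/2^{j+1} \right) \right| \leq \theta
\end{equation*}
\emph{for every $a \in \Z_2[G]$ whose bilinear form $a^{(2)}$ has rank at least $\rho$.}

\medskip

\noindent\emph{Proof.} Suppose that the inequality fails. Applying the Cauchy-Schwarz inequality $j$ times, and then \eqref{differences}, gives
\begin{equation*}
   \theta^{2^j} \leq \mathbb{E}_{f,f_1,\ldots,f_j} \, \psi \left( \Delta_{f_1} \cdots \Delta_{f_j} a(f) / 2^{j+1} \right) = \mathbb{E} (-1)^{a^{(j)}}.
\end{equation*}
Hence $a^{(j)} = \sum_{i=1}^t \Phi_i \Phi_i'$, with $t$ depending only on $j$ and $\theta$. Label the factors so that $\Phi_i'$ does not involve the first variable, and consider
\begin{equation*}
   Q(f) = \prod_{i=1}^t \left( 1 + \Phi_i'(f,\ldots,f) \right).
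\end{equation*}
This is a polynomial function on $V$ of degree at most $t(j-1)$, and $Q(0) = 1$. A non-zero polynomial function of degree at most $m$ over $\F_2$ is non-zero on a set of measure at least $2^{-m}$. By \eqref{repeat}, every $f$ with $Q(f) = 1$ lies in the radical of $a^{(2)}$. Therefore $a^{(2)}$ has rank at most $t(j-1)$, and we may take $\rho = t(j-1)+1$. \qed

\subsection{Proposition} \emph{Given $\fo$, an integer $N$ and $\varepsilon > 0$, there is an integer $\rho$, independent of $V$, with the following property. Let $A$ be an $h' \times h$ matrix over $\fo[G]$, with $h \leq h' \leq N$. Assume that the bilinear form ${}^tu' A^{(2)} u$ has rank at least $\rho$ for all non-zero $u \in \F_2^h$ and $u' \in \F_2^{h'}$. Then}
\begin{equation*}
   \mu \left\{ f \in V \mid A(f) : \fo^h \rightarrow \fo^{h'} \text{ is not injective} \right\} \leq \varepsilon.
\end{equation*}

\noindent\emph{Proof.} If $A(f)$ is not injective, then neither is its transpose, because $h \leq h'$. So there are vectors $x(f)$ and $x'(f)$, with non-zero reductions, such that $A(f) x(f) = 0$ and ${}^t x'(f) A(f) = 0$. There are at most $4^N$ possibilities for the pair of reductions. Fix one of them, $(u,u')$, and let $Z$ be the corresponding set of $f$. It suffices to show that $\mu(Z)$ is small when $\rho$ is large.

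Lift $u$ and $u'$ to vectors with entries $0$ and $1$, and lift the reduction map $\fo \rightarrow \F_2$ to a $\Z_2$-linear map $\lambda : \fo \rightarrow \Z_2$. Let
\begin{equation*}
   a = \lambda( {}^t u' A u) \in \Z_2[G],
\end{equation*}
so that $a^{(2)} = {}^tu' A^{(2)} u$. We claim that, for $f, f' \in Z$,
\begin{equation} \label{cone}
   A(f) \equiv A(f') \bmod 2^j \quad \text{implies} \quad a(f) \equiv a(f') \bmod 2^{j+1}.
\end{equation}
Indeed, write $A(f) - A(f') = 2^j C$. Multiplying by ${}^tx'(f')$ on the left and by $x(f)$ on the right gives ${}^tx'(f') \, C \, x(f) = 0$. Hence ${}^tu' C u \in \varpi \fo$, and its image under $\lambda$ is even.

For $j \geq 2$, call the fibres of $f \mapsto A(f) \bmod 2^j$ the cells of level $j$. There are at most $2^{jm}$ of them, where $m = N^2 [\fo : \Z_2]$. Let $Z_j$ be the union of the cells of level $j$ which meet $Z$, and let $Y$ be one of these cells. On $Y$, the function $\psi(a(f)/2^{j+1})$ is constant up to sign. By \eqref{cone}, it is constant on $Y \cap Z_{j+1}$. It follows that
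\begin{equation} \label{halving}
   \mu(Y \cap Z_{j+1}) \leq \tfrac{1}{2} \mu(Y) + \tfrac{1}{2} \left| \mathbb{E}_f \, \mathbf{1}_Y(f) \, \psi \left( a(f)/2^{j+1} \right) \right|.
\end{equation}

By Fourier inversion on the group of matrices modulo $2^j$, the function $\mathbf{1}_Y$ is an average of functions $\xi \, \psi(b(f)/2^j)$, with $|\xi| = 1$ and $b \in \Z_2[G]$. Now $(a+2b)^{(2)} = a^{(2)}$, so Lemma~2.2 applies to each $a + 2b$. Thus, given $J$ and $\theta$, we may choose $\rho$ so that the absolute value in \eqref{halving} is at most $\theta$ for $2 \leq j < J$. Summing over the cells gives $\mu(Z_{j+1}) \leq \frac{1}{2} \mu(Z_j) + 2^{jm} \theta$. Consequently
\begin{equation*}
   \mu(Z) \leq \mu(Z_J) \leq 2^{2-J} + J \, 2^{Jm} \theta.
\end{equation*}
To conclude, take $J$ large and then $\theta$ small. \qed

\section{Zeros of $L$-functions and flat cohomology}

\subsection{Admissible points}
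Call $s \in \mathbb{C}$ \emph{admissible} if $\beta = 2^s$ is algebraic and $\Q(\beta)$ has a place, with residue field $\F_2$, at which both $\beta$ and $2/\beta$ have positive valuation. The central point $s = 1/2$ is admissible. So is any $s$ for which $\beta$ is a root of $x^2+2$ or of $x^2 \pm 2x + 2$.

Fix an admissible $s$ and such a place. From now on, $\fo$ is the ring of integers of the completion $\Q_2(\beta)$. For $s = 1/2$ we have $\fo = \Z_2[\sqrt{2}]$.

We use contravariant Dieudonn\'e theory \cite{demazure}. Let $\cH$ be the $2$-divisible group over $\F_2$ with Dieudonn\'e module $\fo$, on which Frobenius acts by $\beta$ and Verschiebung by $2/\beta$. It carries an action of $\fo$; write $\cH_n = \cH[\varpi^n]$. The Dieudonn\'e module of $\cH_1$ is $\F_2$, with both operators equal to zero. Hence $\cH_1 \simeq \alpha_2$.

\subsection{The functor $T$}
Cohomology of finite group schemes is taken in the fppf topology. Let $R$ be a reduced $\F_2$-algebra. Since $\alpha_2$ is the kernel of squaring on $\mathbb{G}_a$, we have $H^1(R,\alpha_2) = B(R)$ and $H^0(R,\alpha_2) = H^2(R,\alpha_2) = 0$. By induction, $H^0$ and $H^2$ vanish for every $\cH_n$, and the sequences
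\begin{equation*}
   0 \longrightarrow H^1(R,\cH_m) \longrightarrow H^1(R,\cH_{m+n}) \xrightarrow{\ \varpi^m \ } H^1(R,\cH_n) \longrightarrow 0
\end{equation*}
are exact. Define
\begin{equation*}
   T(R) = \varprojlim_n H^1(R,\cH_n).
\end{equation*}
Passing to the limit over $m$ shows that $T(R)$ is a torsion free, $\varpi$-adically complete $\fo$-module, and that
\begin{equation} \label{reduction}
   T(R)/\varpi T(R) = B(R).
\end{equation}
This is functorial in $R$ and compatible with finite products. Notice that a ring homomorphism which is injective on $B$ is injective on $T$.

\subsection{Proposition} \emph{Let $\chi$ be a quadratic character with $D_\chi \neq 0$, let $E/k$ be its quadratic extension, and let $\sigma$ be the involution of $E$. Suppose that $L(s,\chi) = 0$. Then, for any non-empty finite set $S$, there is a non-zero $c \in T(R_E)$ with $\sigma c = -c$, whose image in $T(E_S)$ belongs to $T(\cO_{E,S})$.}

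\medskip

\noindent\emph{Proof.} Let $C$ be the smooth projective curve of $E$. It is geometrically connected over $\F_q$. Let $J$ be its Jacobian, and let $\mathbb{D}$ be the part of the rational Dieudonn\'e module of $J[2^\infty]$ on which $\sigma = -1$. Let $F$ be the Frobenius of $\mathbb{D}$. The linear operator $F^r$ has characteristic polynomial $Q(x) = \prod (x - \alpha_i) \in \Z[x]$, where $L(s,\chi) = \prod (1 - \alpha_i q^{-s})$. The hypothesis says that $Q(\beta^r) = 0$.

Viewed as a $\Q_2$-linear operator, $F$ has characteristic polynomial $Q(x^r)$. This is divisible by the minimal polynomial of $\beta$ over $\Q_2$. Hence there is a non-zero $\Q_2[F]$-linear map $\Q_2(\beta) \rightarrow \mathbb{D}$. A multiple of it comes from a non-zero homomorphism $J[2^\infty] \rightarrow \cH$ over $\F_q$, on which $\sigma$ acts by $-1$. Its Cartier dual is a non-zero anti-invariant element of
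\begin{equation*}
   \varprojlim_n \Hom_{\F_q}(\cH_n^\vee, {\rm Pic}_C).
\end{equation*}

For a finite commutative group scheme $\mathcal{G}$ over $\F_q$, the first direct image of $\mathcal{G}$ under $C \rightarrow {\rm Spec} \, \F_q$ is the sheaf of homomorphisms from $\mathcal{G}^\vee$ to ${\rm Pic}_C$ (Proposition~6.2.1 of \cite{raynaud}). Since $B(\F_q) = 0$, both $H^1(\F_q,\cH_n)$ and $H^2(\F_q,\cH_n)$ vanish. The Leray spectral sequence then identifies the above limit with $\varprojlim H^1(C,\cH_n)$.

Let $c$ be the restriction of this class to ${\rm Spec} \, R_E$. It is integral at $S$, because it comes from $C$. It is non-zero, because a section of a finite torsor over a dense open subset of a normal curve extends to the whole curve. \qed

\section{The matrix of a family of twists}

\subsection{Topologically free modules}
Let $\Gamma$ be a finite elementary abelian $2$-group. Call an $\fo[\Gamma]$-module $M$ \emph{topologically free} if it is torsion free and $\varpi$-adically complete, and $\overline{M} = M/\varpi M$ is free over $\F_2[\Gamma]$. The augmentation ideal of $\F_2[\Gamma]$ is nilpotent. Hence any lift of a basis of the coinvariants $\overline{M}_\Gamma$ identifies $M$ with the completion of a free $\fo[\Gamma]$-module. The norm element identifies $\overline{M}_\Gamma$ with $\overline{M}{}^\Gamma$.

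If $\Gamma = G \times \langle \sigma \rangle$, the submodules $M^\pm$ on which $\sigma = \pm 1$ are then topologically free over $\fo[G]$, and both have reduction $\overline{M}{}^\sigma$.

Let $\partial : M^0 \rightarrow M^1$ be a homomorphism of topologically free $\fo[\Gamma]$-modules. Suppose that the induced map on the $\Gamma$-invariants of the reductions has kernel and cokernel of finite dimensions $h$ and $h'$. Then there are decompositions
\begin{equation} \label{splitting}
   M^0 \simeq M \oplus \fo[\Gamma]^h, \qquad M^1 \simeq M \oplus \fo[\Gamma]^{h'}, \qquad \partial = {\rm id}_M \oplus A,
\end{equation}
where the entries of the matrix $A$ lie in the maximal ideal of $\fo[\Gamma]$. To see this, lift a basis of the kernel and a basis of a complement to it. The latter lifts span $M$ topologically, and their images under $\partial$ extend to a topological basis of $M^1$ by adding $h'$ elements. Finally, modify the first $h$ lifts by elements of $M$, so that their images lie in the span of these $h'$ elements.

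The \emph{index} of a linear map is the dimension of its kernel minus that of its cokernel. When $\Gamma$ is trivial, \eqref{splitting} shows that $\partial[1/2]$ and $\partial \bmod \varpi$ have the same index.

\subsection{Local conditions}
Let $\chi \in \sF(D)$, $D \neq 0$, with quadratic extension $E$ and involution $\sigma$. Let $S$ be a non-empty finite set of places containing every $v$ with $D_v \geq 2$. Set
\begin{equation*}
   m_v = \max(D_v,1), \qquad \fm = \sum_{v \in S} m_v v, \qquad \fp^\fm = \prod_{v \in S} \fp_v^{m_v} \subset k_S.
\end{equation*}
The extension $E/k$ is weakly ramified outside $S$. By Lemma~1.3 and \eqref{reduction}, the modules $T(R_E)^\pm$ and $T(E_S)^\pm$ have reductions $B(R_k)$ and $B(k_S)$.

The submodule $T(\cO_{E,S})^-$ is closed and saturated in $T(\cO_{E,S})$. So its reduction embeds in $B(\cO_{E,S}) \subset B(E_S)$, as a subspace $\cL$ of $B(k_S)$. Consequently
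\begin{equation*}
   \mathcal{Q} = T(E_S)^- / T(\cO_{E,S})^-
\end{equation*}
is torsion free and complete, with reduction $B(k_S)/\cL$. All that we need to know about $\cL$ is
\begin{equation} \label{sandwich}
   d \fp^\fm \subset \cL \subset \left\{ \omega \in B(k_S) \mid \ord_v(\omega) \geq -m_v \text{ for } v \in S \right\}.
\end{equation}
For the first inclusion, $(1-\sigma) T(\cO_{E,S})$ reduces to $d \Tr(\cO_{E,S})$, and this trace is $\prod_{v \in S} \fp_v^{D_v}$ by \eqref{different}. For the second, an element of $\cL$ is regular over $E$, and \eqref{different} bounds its pole at $v$ by $D_v$.

Consider the localization map
\begin{equation*}
   \bar{\partial} : B(R_k) \longrightarrow B(k_S)/\cL.
\end{equation*}
Let $h$ and $h'$ be the dimensions of its kernel and cokernel over $\F_2$.

\subsection{Lemma} \emph{The kernel of $\bar{\partial}$ is contained in $H^0(X,\Omega(\fm))$. Every linear form on its cokernel is given by}
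\begin{equation} \label{functional}
   dz \mapsto \sum_{v \in S} \Tr_{\kappa_v/\F_2} \Res_v(z \omega'), \quad z \in k_S,
\end{equation}
\emph{for a unique $\omega' \in H^0(X,\Omega(\fm))$. Furthermore, $h \leq h' \leq r(g - 1 + \deg \fm)$.}

\medskip

\noindent\emph{Proof.} The first assertion follows from \eqref{sandwich}. Also by \eqref{sandwich}, the cokernel is a quotient of $k_S/(R_k + \fp^\fm) = H^1(X,\cO(-\fm))$. Serre duality then gives the second assertion and the bound for $h'$.

It remains to prove that $h \leq h'$. For $k' = k$ or $E$, consider
\begin{equation*}
   \partial_{k'} : T(R_{k'}) \longrightarrow T(k'_S)/T(\cO_{k',S}).
\end{equation*}
Squaring is an injective endomorphism of the two-term complex $R_{k'} \rightarrow k'_S/\cO_{k',S}$, whose cohomology is finite. Its cokernel is the reduction of $\partial_{k'}$. By the long exact sequence, this reduction has index zero, and hence so does $\partial_{k'}[1/2]$.

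Now $\partial_E[1/2]$ is the direct sum of $\partial^+[1/2]$ and $\partial^-[1/2]$, where
\begin{equation*}
   \partial^\pm : T(R_E)^\pm \longrightarrow T(E_S)^\pm / T(\cO_{E,S})^\pm.
\end{equation*}
The maps $T(R_k) \rightarrow T(R_E)^+$ and $T(k_S) \rightarrow T(E_S)^+$ are isomorphisms, since their reductions are. Thus $\partial^+$ is $\partial_k$ followed by a surjection, and $\partial^+[1/2]$ has index at least zero. It follows that $\partial^-[1/2]$ has index at most zero. The reduction of $\partial^-$ is $\bar{\partial}$, so this index is $h - h'$. \qed

\subsection{The family}
Let $P \notin S$ be a place. Let $V$ be an $\F_2$-subspace of $H^0(X,\cO(P - \fm))$, of dimension at least $2$, such that $\chi \neq \chi_f$ for all $f \in V$. A non-zero $f \in V$ vanishes on $S$, so it has a simple pole at $P$. In particular, $f \mapsto \chi_f$ is injective on $V$.

For $f \in V$, the series $y_f = f + f^2 + f^4 + \cdots$ converges to a solution of $y^2 + y = f$ in $\fp^\fm$. It is additive in $f$, and the $y_f$ generate a subfield $K$ of $k_S$. This field is Galois over $k$ with group $G = \Hom(V,\F_2)$, acting by $\gamma y_f = y_f + \langle f,\gamma \rangle$. The places of $S$ split completely in $K$.

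Let $L = E \otimes_k K$. It is a field with Galois group $G \times \langle \sigma \rangle$, and it is weakly ramified outside $S$. Define
\begin{equation*}
   \partial : M^0 = T(R_L)^- \longrightarrow M^1 = T(L_S)^- / T(\cO_{L,S})^-.
\end{equation*}
By Lemma~1.3 and \S~4.1, $M^0$ is topologically free over $\fo[G]$, with reduction $B(R_K)$. Since $S$ splits in $K$, we have $M^1 = \Map(G,\mathcal{Q})$, which is also topologically free. The reduction of $\partial$ is
\begin{equation} \label{reducedcomplex}
   B(R_K) \longrightarrow \Map(G, B(k_S)/\cL), \qquad \eta \mapsto (\gamma \mapsto \gamma \eta \bmod \cL).
\end{equation}
On $G$-invariants this is $\bar{\partial}$. Therefore \eqref{splitting} provides an $h' \times h$ matrix $A$ over $\fo[G]$. It also identifies $\F_2^h$ with the kernel of $\bar{\partial}$, and $\F_2^{h'}$ with the cokernel.

\subsection{Proposition} \emph{Let $f \in V$ be such that $\chi \chi_f$ is ramified at some place. If $L(s,\chi\chi_f) = 0$, then $A(f)$ is not injective.}

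\medskip

\noindent\emph{Proof.} The quadratic extension of $\chi\chi_f$ is contained in $L$. Proposition~3.3 therefore gives a non-zero $c \in T(R_L)$, integral at $S$, on which $\Gal(L/k)$ acts through $\chi\chi_f$. In other words,
\begin{equation*}
   c \in M^0, \qquad \partial c = 0, \qquad \gamma c = (-1)^{\langle f,\gamma \rangle} c \ \text{ for } \gamma \in G.
\end{equation*}
By \eqref{splitting}, $c$ lies in $\fo[G]^h$. Hence $c = e_f x$, where $e_f = \sum_\gamma (-1)^{\langle f,\gamma \rangle} [\gamma]$ and $x \in \fo^h$ is non-zero. Finally, $0 = Ac = e_f A(f) x$. \qed

\section{A residue formula}

We keep the notation of \S~4.4. For a place $v$, residues are taken with values in $\kappa_v$.

\subsection{Proposition} \emph{Let $u \in \F_2^h$ correspond to $\omega \in \ker \bar{\partial}$. Let $u' \in \F_2^{h'}$, viewed as a linear form on the cokernel of $\bar{\partial}$, correspond to $\omega'$ by \eqref{functional}. Then, for all $f_1, f_2 \in V$,}
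\begin{equation} \label{residueformula}
   {}^tu' A^{(2)}(f_1,f_2) \, u = \Tr_{\kappa_P/\F_2} \left( \Res_P(f_1 \omega) \Res_P(f_2 \omega') \right).
\end{equation}

\noindent\emph{Proof.} Both sides are bilinear and $\dim V \geq 2$, so we may assume that $f_1$ and $f_2$ are linearly independent. Write $y_i = y_{f_i}$, let $K' = k(y_1,y_2)$, and let $H = \Gal(K'/k)$. Let $\gamma_i \in H$ add $1$ to $y_i$ and fix the other generator, and set $\epsilon_i = 1 + [\gamma_i] \in \F_2[H]$. Then $\epsilon_i^2 = 0$, and $\epsilon_1 \epsilon_2$ is the norm element.

Take invariants of \eqref{reducedcomplex} under $\Gal(K/K')$. By Lemma~1.3, we obtain
\begin{equation*}
   \partial_H : B(R_{K'}) \longrightarrow \Map(H, B(k_S)/\cL).
\end{equation*}
By \eqref{splitting}, $\partial_H$ is the direct sum of an isomorphism and the image $A_H$ of $A$ over $\F_2[H]$. An element $\gamma \in G$ maps to $(1 + \langle f_1,\gamma \rangle \epsilon_1)(1 + \langle f_2,\gamma \rangle \epsilon_2)$, and the entries of $A$ lie in the maximal ideal. Thus
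\begin{equation} \label{AH}
   A_H = A^{(1)}(f_1) \, \epsilon_1 + A^{(1)}(f_2) \, \epsilon_2 + A^{(2)}(f_1,f_2) \, \epsilon_1 \epsilon_2.
\end{equation}
We compute $A_H u$ by evaluating $\partial_H$ on an explicit element of trace $\omega$.

Choose a uniformizer $t$ at $P$, and write
\begin{equation*}
   f_i = c_i t^{-1} + \cdots, \qquad \omega = (w + \cdots) \, dt, \qquad \omega' = (w' + \cdots) \, dt,
\end{equation*}
with $c_i, w, w' \in \kappa_P$. Since $S$ is non-empty, there is a $z \in k$, regular outside $S \cup \{ P \}$, with polar part $c_1 c_2 w \, t^{-1}$ at $P$. Then $f_1 f_2 \omega + dz$ has at most a simple pole at $P$. Define
\begin{equation*}
   \eta = y_1^2 y_2^2 \, \omega + dz.
\end{equation*}
This is an exact differential of $K'$, regular away from $S \cup \{ P \}$, and $\epsilon_1 \epsilon_2 \eta = \omega$.

We check that $\eta$ is regular above $P$. Each of $f_1$, $f_2$ and $f_1 + f_2$ has a simple pole there. So $P$ is totally ramified in $K'$, with $e = 4$ and $\delta = 6$. At the place above $P$, the functions $f_i$ and $y_i$ have orders $-4$ and $-2$, while $dt$ has order $6$. From $y_i^2 = f_i + y_i$ we get
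\begin{equation*}
   \eta = (f_1 f_2 \omega + dz) + (f_1 y_2 + f_2 y_1 + y_1 y_2) \, \omega.
\end{equation*}
The two terms have orders at least $-4+6$ and $-6+6$, respectively. Hence $\eta \in B(R_{K'})$.

Next, we localize at $S$. The conjugates of $\eta$ are
\begin{equation*}
   (y_1^2 + a_1)(y_2^2 + a_2) \, \omega + dz, \quad a_1, a_2 \in \F_2.
\end{equation*}
Here $\omega \in \cL$, by hypothesis. The differentials $y_1^2 \omega$, $y_2^2 \omega$ and $y_1^2 y_2^2 \omega$ are exact, and they have order at least $m_v$ at each $v \in S$, because $y_i \in \fp^\fm$. They therefore belong to $d\fp^\fm \subset \cL$. We conclude that $\partial_H \eta$ is the constant function with value $dz \bmod \cL$.

Let $x \in \F_2[H]^h$ be the component of $\eta$ given by \eqref{splitting}. Since $\epsilon_1 \epsilon_2 \eta = \omega$, we have $x \equiv u$ modulo $(\epsilon_1,\epsilon_2)$. By the previous paragraph, $A_H x = \epsilon_1 \epsilon_2 \, \xi$, where $\xi \in \F_2^{h'}$ is the class of $dz$ in the cokernel of $\bar{\partial}$. Comparing the coefficients of $\epsilon_i$ by means of \eqref{AH} gives $A^{(1)}(f_i) u = 0$. As $u$ is arbitrary, $A^{(1)}(f_i) = 0$. The coefficient of $\epsilon_1 \epsilon_2$ now gives $A^{(2)}(f_1,f_2) u = \xi$.

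Finally, $z \omega'$ is regular outside $S \cup \{ P \}$. By \eqref{functional} and the residue theorem,
\begin{equation*}
   {}^tu' \xi = \Tr_{\kappa_P/\F_2} \Res_P(z \omega') = \Tr_{\kappa_P/\F_2}(c_1 c_2 w w').
\end{equation*}
This is the right hand side of \eqref{residueformula}. \qed

\subsection{Corollary} \emph{Assume that $\deg P > 2g - 2 + \deg \fm$. Then, for all non-zero $u$ and $u'$, the form ${}^tu' A^{(2)} u$ has rank at least $2 \dim_{\F_2} V - r \deg P$.}

\medskip

\noindent\emph{Proof.} The differentials $\omega$ and $\omega'$ are non-zero sections of $\Omega(\fm)$, a line bundle of degree less than $\deg P$. Hence they do not vanish at $P$, that is, $ww' \neq 0$. The form $\Tr(c_1 c_2 w w')$ is then non-degenerate on $\kappa_P$, which has dimension $r \deg P$. Taking polar parts embeds $V$ in $\kappa_P$, and restriction to a subspace lowers the rank by at most twice the codimension. \qed

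\subsection{Example}
Let $k = \F_2(t)$, $\chi = \chi_{t^3}$, $S = \{ \infty \}$ and $\beta = \sqrt{-2}$. Then $h = h' = 1$ and $\omega = \omega' = dt$. Let $V$ consist of the functions $f = a/(t^3+t+1)$ with $\deg a \leq 1$. The form \eqref{residueformula} is non-zero on $V$, so the four values $L(s,\chi\chi_f)$ cannot all vanish. Counting points gives the following polynomials in $x = 2^{-s}$:
\begin{equation*}
   \begin{array}{ll}
   a = 0: & 1 + 2x^2, \\
   a = t: & 1 + 2x + 4x^2 + 5x^3 + 8x^4 + 10x^5 + 16x^6 + 16x^7 + 16x^8, \\
   a = t+1: & 1 - 2x + 2x^2 - x^3 - 2x^5 + 8x^6 - 16x^7 + 16x^8, \\
   a = 1: & 1 - x^3 - 2x^5 + 16x^8.
   \end{array}
\end{equation*}
The first three are divisible by $1 + 2x^2$, and the last one is not.

\section{Non-vanishing}

We first treat one conductor at a time. The theorem of the introduction then follows by counting.

\subsection{Theorem} \emph{Let $s$ be admissible, for example $s = 1/2$. Given $b \geq 0$ and $\varepsilon > 0$, there is an integer $n_0$ such that}
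\begin{equation*}
   \# \left\{ \chi \in \sF(D) \mid L(s,\chi) = 0 \right\} \leq \varepsilon \, \# \sF(D)
\end{equation*}
\emph{for every effective divisor $D$ with $\ex(D) \leq b$ and $\deg D \geq n_0$.}

\medskip

\noindent\emph{Proof.} Fix a place $v_0$, and an integer $l$ with $2^{-l} \leq \varepsilon/3$. Set $N = r(g + 2b + \deg v_0)$, and let $\rho$ be given by Proposition~2.3 for $\fo$, $N$ and $\varepsilon/3$. None of these choices depends on $D$.

Let $S$ consist of $v_0$ and the places with $D_v \geq 2$. The divisor $\fm$ of \S~4.2 depends only on $D$, and $\deg \fm \leq 2b + \deg v_0$. Let $P$ be a place of largest degree in the support of $D$. There are finitely many places of each degree and $\ex(D) \leq b$, so $\deg P$ tends to infinity with $\deg D$. For $n_0$ large, we then have $P \notin S$ and $\deg P > 2g - 2 + \deg \fm$.

By Riemann-Roch, $W = H^0(X,\cO(P-\fm))$ has dimension at least $r \deg P - N$ over $\F_2$. Let $V$ be a subspace of codimension $l$ in $W$. Increasing $n_0$, we may assume that $\dim V \geq 2$ and
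\begin{equation*}
   2 \dim V - r \deg P \geq r \deg P - 2(N+l) \geq \rho.
\end{equation*}

Regard $V$ as a group of characters, and partition $\sF(D)$ according to the cosets of $V$. Let $\chi \in \sF(D)$. Multiplication by $\chi_f$ does not change the conductor of $\chi$, unless it cancels the polar part at $P$. Hence the coset $\chi V$ has at least $\#V - 1$ elements in $\sF(D)$.

Suppose first that $\chi \notin V$, and let $A$ be the matrix of \S~4.4. By Lemma~4.3 and Corollary~5.2, it satisfies the hypotheses of Proposition~2.3. By Proposition~4.5, the $L$-function therefore vanishes at $s$ for at most $(\varepsilon/3) \# V$ elements of $\chi V \cap \sF(D)$. This is a proportion of at most $2\varepsilon/3$.

There remains the coset $V$ itself, which meets $\sF(D)$ only if $D = P$. In that case $\sF(D)$ contains $\chi_f$ for every non-zero $f \in W$. So this coset accounts for a proportion of at most $2^{-l} \leq \varepsilon/3$ of $\sF(D)$. \qed

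\subsection{Theorem} \emph{Let $k$ be a global function field of characteristic $2$. Then:}
\begin{itemize}
   \item[(i)] (Non-vanishing) \emph{For every admissible $s$, and in particular for $s = 1/2$,}
   \begin{equation*}
      \lim_{n \rightarrow \infty} \frac{\# \left\{ \chi \in \sF(n) \mid L(s,\chi) \neq 0 \right\}}{\# \sF(n)} = 1.
   \end{equation*}
   \item[(ii)] (Ranks) \emph{If $\mathcal{E}$ is a supersingular elliptic curve over $\F_2$, the proportion of $\chi \in \sF(n)$ for which $\mathcal{E}^\chi(k)$ is finite tends to $1$ as $n \rightarrow \infty$.}
\end{itemize}

\medskip

\noindent\emph{Proof.} By Lemma~1.4 and Theorem~6.1, the proportion of $\chi \in \sF(n)$ with $L(s,\chi) = 0$ is at most $C q^{-b/2} + \varepsilon$ for all large $n$. Since $b$ and $\varepsilon$ are arbitrary, this proves (i).

A Frobenius eigenvalue $\beta = 2^s$ of $\mathcal{E}$ is a root of $x^2 + 2$ or of $x^2 \pm 2x + 2$, so $s$ is admissible. Let $\chi \in \sF(n)$, $n \geq 1$, and let $J$ be the Jacobian of the corresponding double cover of $X$. A point of infinite order in $\mathcal{E}^\chi(k)$ is a non-constant anti-invariant morphism from this cover to $\mathcal{E}$. It gives a non-zero anti-invariant homomorphism $J \rightarrow \mathcal{E}$ over $\F_q$. Then $\beta^r$ is a Frobenius eigenvalue on the anti-invariant part of $J$, and $L(s,\chi) = 0$. Thus (ii) follows from (i). \qed

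\end{document}
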